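\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ss}{\mathbb S}
\newcommand{\e}{\varepsilon}
\newcommand{\DD}{\mathcal D}
\newcommand{\RR}{\mathcal R}
\newcommand{\VV}{\mathcal V}
\newcommand{\CC}{\mathcal C}
\newcommand{\bc}{\mathbf c}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Optimal regularity of the homogenized boundary data]
{Optimal regularity of boundary data in periodic homogenization of elliptic systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the regularity of the boundary data obtained in the limit when the
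coefficients of a divergence type elliptic system and its Dirichlet data both
oscillate periodically. This data was known to be Lipschitz on part of the
boundary for layered media (Aleksanyan), and to lie in $W^{1,p}$ for every
finite $p$ in general (Shen and Zhuge). We prove that it is always Lipschitz on
the whole boundary, and that generically it is not differentiable at any point
with rational normal. Both facts come from a description of all its
singularities: the data is a smooth function plus a rapidly convergent series of
cones, one for each rational direction. We also prove the Lipschitz bound on
boundary layer tails for coefficients that are only H\"older continuous.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^d$, $d\ge2$, be a bounded domain. We are concerned with the
limit as $\e\to0$ of the solutions $u_\e:D\to\R^N$ of
\begin{equation}\label{problem}
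-\nabla\cdot\big(A(x/\e)\nabla u_\e\big)=0\ \text{ in }D,\qquad
u_\e=g(x,x/\e)\ \text{ on }\partial D .
\end{equation}
The real tensor $A=(A^{\alpha\beta}_{ij})$ acts on $d\times N$ matrices by
$(AF)^i_\alpha=A^{\alpha\beta}_{ij}F^j_\beta$, repeated indices being summed.
No symmetry is required.

\medskip
\noindent\textbf{Assumptions.} We work with the following standard hypotheses.
\begin{itemize}
\item[(A1)] (Periodicity) $A(y)$ and $g(x,y)$ are $\Z^d$-periodic in $y$.
\item[(A2)] (Ellipticity) For some $\lambda\in(0,1]$ and all
$F\in\R^{d\times N}$ one has $AF\cdot F\ge\lambda|F|^2$ and
$|AF|\le\lambda^{-1}|F|$.
\item[(A3)] (Smoothness) $A$, $g$ and $\partial D$ are of class $C^\infty$.
\item[(A4)] (Geometry) $D$ is convex, and $\partial D$ has positive principal
curvatures.
\end{itemize}

The limit problem was identified by G\'erard-Varet and Masmoudi.

\begin{theorem}[see \cite{GM2}]\label{thm-GM}
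Under (A1)--(A4) there is $g^*\in L^\infty(\partial D)$ such that $u_\e$
converges in $L^2(D)$, at an algebraic rate, to the solution of the homogenized
system with Dirichlet data $g^*$.
\end{theorem}

If $n(x)$ is the inward unit normal, then
\begin{equation}\label{gstar}
g^*(x)=\mu\big(n(x),g(x,\cdot)\big)\qquad\text{for a.e. }x\in\partial D .
\end{equation}
Here $\mu(n,\phi)$, the \emph{boundary layer tail}, is the limit far from the
boundary of the bounded solution in the halfspace $\{y\cdot n>0\}$ with
periodic data $\phi$. It is well defined for every irrational direction $n$
\cite{Pr}; see Section \ref{sec-layers}.

The question of the regularity of $g^*$ was taken up by Aleksanyan \cite{Al}
for layered media, that is, under the additional hypothesis
\begin{itemize}
\item[(A5)] $(\nu_0\cdot\nabla)A=0$ for some non-zero $\nu_0\in\Z^d$.
\end{itemize}
The main theorem of \cite{Al} states that $g^*$ is then Lipschitz on each set
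$\{|n(x)\cdot\nu_0|>\tau\}$, with a constant depending on $\tau>0$. When the
correctors of the adjoint operator vanish, $g^*$ is smooth \cite{ASS,Al}. For
general $A$, Sobolev estimates were obtained by Armstrong, Kuusi, Mourrat and
Prange \cite{AKMP} and by Shen and Zhuge \cite{SZ1}, and H\"older continuity of
any order below $1/d$ by Feldman and Zhang \cite{FZ}. The strongest result we
know of is the following.

\begin{theorem}[see {\cite[Theorem 1.1]{SZ2}}]\label{thm-SZ}
Under (A1)--(A4), $g^*\in W^{1,p}(\partial\nobreak D)$ for all $p<\infty$.
\end{theorem}

This leaves open whether $g^*$ is Lipschitz, and whether anything prevents it
from being smooth. We answer both questions. Let $\VV\subset\R^d$ be a linear
subspace containing all Fourier frequencies of $A$. One may always take
$\VV=\R^d$, and under (A5) one may take $\VV=\nu_0^\perp$. Put
\[
\Gamma=\Z^d\cap\VV,\qquad \RR=\{\xi/|\xi|:\ \xi\in\Gamma\setminus\{0\}\},
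\]
and for $\nu\in\RR$ let the \emph{height} $h(\nu)$ be the length of the shortest
non-zero integer vector parallel to $\nu$. With $P_n\xi=\xi-(\xi\cdot n)n$, let
\[
\mathcal A_\kappa=\{n\in\Ss^{d-1}:\ |P_n\xi|\ge\kappa|\xi|^{-2}\text{ for all }
\xi\in\Z^d\setminus\{0\}\}.
\]
Almost every direction is \emph{Diophantine}, i.e.\ belongs to some
$\mathcal A_\kappa$ with $\kappa>0$.

\begin{theorem}[The Regularity Theorem]\label{thm-main}
Assume (A1)--(A4). After a change on a null set, $g^*$ has the following
properties.
\begin{itemize}
\item[(a)] It is Lipschitz on all of $\partial D$, and
\[
\|g^*\|_{W^{1,\infty}(\partial D)}\le
C(A,D)\int_{\T^d}\|g(\cdot,y)\|_{C^1(\partial D)}\,dy .
\]
\item[(b)] It is differentiable at every $x$ with $n(x)\notin\RR$, and has
one-sided directional derivatives at the remaining points.
\item[(c)] It belongs to $W^{s,p}(\partial D)$ whenever $1<p<\infty$ and
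$0\le s<1+\frac{d-1}p$.
\item[(d)] It has Taylor expansions of all orders at every point with
Diophantine normal.
\item[(e)] It is $C^\infty$ on $\{x:n(x)\notin\VV\}$. In particular, under (A5)
it is $C^\infty$ on $\{x:n(x)\cdot\nu_0\ne0\}$.
\end{itemize}
\end{theorem}

Parts (a), (b) and (c) are sharp, and not only for special coefficients. For a
given $\VV$, let $\mathcal P$ be the set of pairs $(A,\phi)$ such that $A$
satisfies (A1)--(A3) for some $\lambda$ and has its frequencies in $\VV$, and
$\phi\in C^\infty(\T^d;\R^N)$. We give $\mathcal P$ the $C^\infty$ topology.

\begin{theorem}[Optimality]\label{thm-opt}
Let $d\ge2$ and $N\ge1$. For all $(A,\phi)$ in a dense $G_\delta$ subset of
$\mathcal P$, the following holds for $g(x,y)=\phi(y)$ and every smooth $D$
satisfying (A4). If $n(x)\in\RR$, then $g^*$ is not differentiable at $x$, and
it is not of class $W^{1+(d-1)/p,\,p}$ near $x$ for any $1<p<\infty$.
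\end{theorem}

Taking $\VV=\R^d$, we see that generically $g^*$ is not $C^1$ on any open subset
of $\partial D$. Both theorems rest on the next one, in which the domain plays
no role. Around $\nu\in\RR$ we use the polar coordinates
\[
n_\nu(r,\eta)=\nu\cos r+\eta\sin r,\qquad 0\le r\le1,\quad
\eta\in\Ss_\nu:=\Ss^{d-1}\cap\nu^\perp .
\]

\begin{theorem}[The Structure Theorem]\label{thm-str}
Let $A$ satisfy (A1)--(A3). There is a continuous $N\times N$ matrix function
$\omega$ on $\Ss^{d-1}\times\T^d$ such that
\begin{equation}\label{mu-omega}
\mu(n,\phi)=\int_{\T^d}\omega(n,y)^\top\phi(y)\,dy
\end{equation}
for irrational $n$ and smooth $\phi$, and
\begin{equation}\label{decomp}
\omega=\omega_0+\sum_{\nu\in\RR}\omega_\nu,\qquad
\omega_\nu\big(n_\nu(r,\eta),y\big)=r\,\Phi_\nu(r,\eta,y).
\end{equation}
Here $\omega_0$ is smooth, $\omega_\nu$ vanishes for
$\dist(n,\nu)\ge\frac12h(\nu)^{-2}$, each $\Phi_\nu$ is smooth on
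$[0,1]\times\Ss_\nu\times\T^d$, and for all $k$ and $M$
\begin{equation}\label{decay}
\|\omega_0\|_{C^k}\le C_k,\qquad \|\Phi_\nu\|_{C^k}\le C_{k,M}\,h(\nu)^{-M}.
\end{equation}
Each constant depends on $A$ only through $\lambda$ and bounds on finitely many
derivatives.
\end{theorem}

We use \eqref{mu-omega} to define $\mu(n,\phi)$ for rational $n$ as well. For
the Lipschitz bound alone, almost no smoothness is needed.

\begin{theorem}\label{thm-holder}
Let $0<\sigma<1$, let $A\in C^{0,\sigma}(\T^d)$ satisfy (A2), and let
$\phi\in C^{1,\sigma}(\T^d;\R^N)$. Then the tail exists for every irrational
direction, and for any two such directions
\[
|\mu(n,\phi)-\mu(m,\phi)|\le C\,\|\phi\|_{C^{1,\sigma}}\,|n-m| ,
\]
where $C$ depends only on $d,N,\lambda,\sigma$ and $\|A\|_{C^{0,\sigma}}$.
\end{theorem}

\begin{example}
Let $D$ be the unit ball and let $A$ depend on $y_1$ only. For this laminate,
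\cite{Al} gives continuity of $g^*$ away from the poles $\pm e_1$. By Theorem
\ref{thm-main}, $g^*$ is Lipschitz on the whole sphere and $C^\infty$ away from
the poles. The poles can be true singularities: by Subsection \ref{sub-opt},
$g^*$ is not differentiable there if $N=1$, $A=(1+z\cos2\pi y_1)I$,
$g=\sin2\pi y_1$, and $z\neq0$ is small.
\end{example}

\noindent\textbf{Notation.} A direction is \emph{rational} if it is parallel to
an integer vector. Distances on $\Ss^{d-1}$ are geodesic. The dot product is
bilinear, and $\langle f,h\rangle=\int_{\T^d}f\cdot\bar h$. For $p\in\C^d$,
$\bc\in\C^N$ and $F\in\C^{d\times N}$ we write $p\otimes\bc=(p_\alpha\bc_i)$ and
$p\cdot F=(p_\alpha F_\alpha^i)\in\C^N$. The Fourier coefficients of $f$ are
$f_\xi$, and $\iint$ is the integral over $\T^d\times\R_+$. The transposed
tensor is $(A^*)^{\alpha\beta}_{ij}=A^{\beta\alpha}_{ji}$. We fix a smooth
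$\theta:\R\to[0,1]$ with $\theta=1$ on $(-\infty,\frac12]$ and $\theta=0$ on
$[\frac34,\infty)$. The constants $C$ and $c$ never depend on the directions
$n$ and $\nu$, or on the truncation levels $K$ and $Q$ used below.

\section{Boundary layer systems and a formula for the tails}\label{sec-layers}

For $n\in\Ss^{d-1}$ and $a\in\R$ let $\Omega_{n,a}=\{y\cdot n>a\}$. The boundary
layer system is
\begin{equation}\label{layer}
\nabla\cdot A\nabla v=0\ \text{ in }\Omega_{n,a},\qquad
v=\phi\ \text{ on }\partial\Omega_{n,a}.
\end{equation}
We need the following consequence of the theory of Avellaneda and Lin \cite{AL}.
It comes from the Poisson kernel bounds of \cite{GM2}; see
\cite[Theorem 2.1 and Remark 2.2]{SZ2} for the form used here.

\begin{theorem}\label{thm-AL}
Let $A$ satisfy (A1)--(A3), and let $\phi$ be bounded and continuous. Then
\eqref{layer} has a bounded solution, which is unique among solutions that are
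$O((1+y\cdot n-a)^{1/2})$, and
\[
|v(y)|+(y\cdot n-a)|\nabla v(y)|\le C\|\phi\|_{L^\infty(\partial\Omega_{n,a})}.
\]
The constant depends only on $d,N,\lambda,\sigma$ and $\|A\|_{C^{0,\sigma}}$.
\end{theorem}

Following G\'erard-Varet and Masmoudi \cite{GM1,GM2}, we lift \eqref{layer} to
$\T^d\times\R_+$. We write $v(y)=U(y,y\cdot n-a)$, as in the recent paper of
Moskow \cite{Mo}, so that the coefficients do not depend on the new variable
$t$. The gradient becomes
\[
\DD_n=\nabla_y+n\,\partial_t .
\]
It will be useful to allow complex coefficients. Call a smooth periodic complex
tensor $B$ \emph{admissible} if $\re(BF\cdot\bar F)\ge\lambda|F|^2$ and
$|BF|\le\lambda^{-1}|F|$ for all $F\in\C^{d\times N}$. Both $A$ and $A^*$ are
admissible.

Let $X_n$ be the space of $U\in L^2_{\rm loc}(\T^d\times[0,\infty);\C^N)$ with
$\DD_nU\in L^2(\T^d\times\R_+)$. Such functions have traces, and
\begin{equation}\label{trace}
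U(y+tn,t)=U(y,0)+\int_0^t(n\cdot\DD_nU)(y+sn,s)\,ds .
\end{equation}
Hence the subspace $X_n^0$ of functions with zero trace is a Hilbert space with
norm $\|\DD_nU\|_{L^2}$. By \eqref{trace} and Hardy's inequality,
$\theta(t/T)U\to U$ in $X_n^0$ as $T\to\infty$. Set
\[
a_n(U,Z)=\iint B\DD_nU\cdot\overline{\DD_nZ}.
\]

\begin{lem}[cf.\ \cite{GM1,GM2}]\label{lem-energy}
Let $B$ be admissible, $n\in\Ss^{d-1}$, and $\psi\in C^\infty(\T^d;\C^N)$. There
is a unique $U\in X_n$ with trace $\psi$ such that $a_n(U,Z)=0$ for all
$Z\in X^0_n$. It is smooth, and $\|\DD_nU\|_{L^2}\le C(\lambda)\|\psi\|_{H^1}$.
Each derivative of $\DD_nU$ is bounded in $L^2(\T^d\times\R_+)$, uniformly in
$n$, in terms of $\lambda$ and finitely many derivatives of $B$ and $\psi$.
\end{lem}

\begin{proof}
Apply the Lax--Milgram lemma to $U-\theta(t)\psi\in X_n^0$. Translations in $y$
preserve $X_n^0$ and commute with $\DD_n$, so difference quotients and induction
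bound all $y$-derivatives of $\DD_nU$. Next,
\begin{gather*}
\partial_t(n\cdot B\DD_nU)=-\nabla_y\cdot B\DD_nU,\\
\partial_tP_n\DD_nU=P_n\nabla_y(n\cdot\DD_nU)-(n\cdot\nabla_y)P_n\DD_nU .
\end{gather*}
Since $\bc\mapsto n\cdot B(n\otimes\bc)$ is invertible, these identities express
$\partial_t\DD_nU$ through $\DD_nU$ and its $y$-derivatives. This bounds the
$t$-derivatives.
\end{proof}

Define the \emph{Dirichlet-to-Neumann map} of $B$ by
$\Lambda_n\psi=-n\cdot B\DD_nU|_{t=0}$. By the lemma, $\Lambda_n\psi$ is bounded
in every $C^k(\T^d)$, uniformly in $n$. If $Z\in X_n$ has smooth trace $f$, then
\begin{equation}\label{green}
a_n(U,Z)=a_n(U,\theta(t)f)=\langle\Lambda_n\psi,f\rangle .
\end{equation}
Applying this to the solutions for $A$ and for $A^*$ gives
$\int\psi\cdot\Lambda^A_n\phi=\int\phi\cdot\Lambda_n^{A^*}\psi$. Also, the mean
over $\T^d$ of the flux $n\cdot B\DD_nU$ is constant and square integrable in
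$t$, so it is zero.

Let $\chi^\gamma$, $1\le\gamma\le d$, be the correctors of $B$. These are the
periodic $N\times N$ matrix functions of mean zero with
$\nabla\cdot B(e_\gamma\otimes\bc+\nabla\chi^\gamma\bc)=0$ for all $\bc\in\C^N$.
Put $\chi_n=n_\gamma\chi^\gamma$, and define matrices $j_n(y)$ and
$\widehat B_n$ by
\[
j_n\bc=n\cdot B(n\otimes\bc+\nabla\chi_n\bc),\qquad
\widehat B_n=\int_{\T^d}j_n .
\]
Testing the cell problem with $\overline{\chi_n\bc}$ gives
$\re(\widehat B_n\bc\cdot\bar\bc)\ge\lambda|\bc|^2$. With $\Lambda_n$ acting on
columns, we may therefore define
\begin{equation}\label{omega}
\omega(n,\cdot)=(j_n+\Lambda_n\chi_n)\,\widehat B_n^{-1},\qquad n\in\Ss^{d-1}.
\end{equation}

The next lemma shows that \eqref{mu-omega} holds with this $\omega$ when
$B=A^*$. The formula is due to Prange \cite{Pr} and to Armstrong, Kuusi, Mourrat
and Prange \cite{AKMP}, and the argument for \eqref{pointwise} is from
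\cite{SZ2}. We include a proof because we need to track the constants.

\begin{lem}\label{lem-tail}
Let $A$ satisfy (A1)--(A3), let $\phi$ be smooth and real with
$\|\phi\|_{C^{1,\sigma}}\le1$, and let $U$ be the solution from Lemma
\ref{lem-energy} for the tensor $A$ and the data $\phi$. Then
$v^a(y)=U(y,y\cdot n-a)$ is the bounded solution of \eqref{layer}, and
\begin{equation}\label{pointwise}
|U|+|\nabla_yU|+|\partial_tU|+(1+t)|\DD_nU|\le C .
\end{equation}
If $n$ is irrational, there is a function $o_n$, depending only on $n$ and
tending to $0$ at infinity, such that with $B=A^*$ in \eqref{omega}
\begin{equation}\label{rate}
\Big|U(y,t)-\int_{\T^d}\omega(n,\cdot)^\top\phi\Big|\le C\,o_n(t),\qquad t\ge1 .
\end{equation}
Here $C$ has the same dependence as in Theorem \ref{thm-AL}.
\end{lem}

\begin{proof}
By \eqref{trace} and Lemma \ref{lem-energy}, $U=O((1+t)^{1/2})$, so $v^a$ is the
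solution of Theorem \ref{thm-AL}. That theorem and the Schauder estimate near
the boundary bound $|U|$ and $(1+t)|\DD_nU|$. For $s>0$ the function
$v^{a-s}-v^a$ is then a bounded solution in $\Omega_{n,a}$ with boundary values
at most $Cs$. Hence it is at most $Cs$ everywhere, and $|\partial_tU|\le C$.
This proves \eqref{pointwise}.

Let $\bc\in\R^N$ and $\Psi=t\bc+\chi_n\bc$. We integrate
$A\DD_nU\cdot\DD_n\Psi$ over $\T^d\times(0,T)$ by parts in two ways, once using
the cell problem and once using the equation for $U$. Since the flux has mean
zero, we get
\begin{align*}
\int_{\T^d}(U(\cdot,T)-\phi)\cdot j_n\bc
={}&\int_{\T^d}(n\cdot A\DD_nU)(\cdot,T)\cdot\chi_n\bc\\
&+\int_{\T^d}\Lambda^A_n\phi\cdot\chi_n\bc .
\end{align*}
The first term on the right is $O(|\bc|/T)$, and the second equals
$\int\phi\cdot\Lambda_n^{B}\chi_n\bc$. Thus
\[
\int_{\T^d}U(\cdot,T)\cdot j_n\bc
=\int_{\T^d}\phi\cdot\omega(n,\cdot)\widehat B_n\bc+O(|\bc|/T).
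\]
If $n$ is irrational, then $n^\perp$ is dense in $\T^d$. So for each $\delta>0$
some disc in $n^\perp$, of radius $\ell(\delta)$, is $\delta$-dense in $\T^d$.
By \eqref{pointwise} the oscillation of $U(\cdot,T)$ is at most
$C(\delta+\ell(\delta)/T)$. Since $j_n$ is bounded in $L^2$ and has mean
$\widehat B_n$, \eqref{rate} follows.
\end{proof}

\noindent\textbf{The strategy of the proof.} The only ingredient of
\eqref{omega} that is not smooth in $n$ is $\Lambda_n$. For the Laplacian it is
the Fourier multiplier $2\pi|P_n\xi|$, which has conical points at
$n=\pm\xi/|\xi|$. We show that the general case is no worse.

In Section \ref{sec-trunc} we discard the frequencies larger than $Q$. The
resulting error is smaller than any power of $1/Q$, uniformly in $n$. What
remains is a finite system of ordinary differential equations, which we solve by
a contour integral. Its Dirichlet-to-Neumann map is smooth in polar coordinates
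around each rational direction of height at most $Q$, and each derivative is
bounded by a power of $Q$. In Section \ref{sec-reg} we interpolate between these
two facts and sum over dyadic $Q$.

Contour formulas of this type are classical for matrix polynomials \cite{GLR},
and playing fast approximation against polynomial losses is a familiar device in
small divisor problems. Fourier truncation of the lifted system is used for
computation in \cite{Mo}. The two-scale structure near a rational direction,
which lies behind our rescaling, was found in \cite{CK,FK,FZ}.

\section{Regularity of truncated Dirichlet-to-Neumann maps with respect to
normals}\label{sec-trunc}

In this section $B$ is admissible and has its frequencies in $\Gamma$. A
periodic function has its frequencies in $\Gamma$ exactly when it is invariant
under translations by $\VV^\perp$. By uniqueness, the correctors have this
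property, and so do $U$ and $\Lambda_n\psi$ whenever $\psi$ has it.

\subsection{The truncated problem}
Let $E_K$ be the space of $\C^N$-valued trigonometric polynomials with
frequencies in $\Gamma_K=\{\xi\in\Gamma:|\xi|\le K\}$, with the $L^2$ norm. Let
$\Pi_K$ be the orthogonal projection onto $E_K$. In particular, $\Pi_0$ is the
mean. For $K\ge1$ and $\psi\in E_K$, the Lax--Milgram lemma gives a unique
$E_K$-valued $U^K\in X_n$ with trace $\psi$ such that $a_n(U^K,Z)=0$ for all
$E_K$-valued $Z\in X_n^0$. Define $\Lambda^K_n:E_K\to E_K$ by
\[
\langle\Lambda_n^K\psi,f\rangle=a_n(U^K,\theta(t)f),\qquad f\in E_K .
\]

\begin{lem}\label{lem-galerkin}
The map $n\mapsto\Lambda^K_n$ is continuous on $\Ss^{d-1}$. If $\psi$ is smooth
with frequencies in $\Gamma$, then for every $M$
\[
\sup_{n\in\Ss^{d-1}}\|\Lambda_n\psi-\Lambda_n^K\Pi_K\psi\|_{L^\infty(\T^d)}
\le C_MK^{-M}.
\]
\end{lem}

\begin{proof}
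Let $n_i\to n$, and let $U_i$ be the truncated solutions with fixed data. The
functions $\DD_{n_i}U_i$ are bounded in $L^2$. By \eqref{trace}, and because
$E_K$ is finite dimensional, $U_i$ is bounded in $H^1(0,T;E_K)$ for each $T$.
Any weak limit lies in $X_n$, has the same trace, and satisfies the equation for
test functions with bounded support in $t$. These are dense, so the limit is the
solution for $n$. Continuity follows.

Now let $U$ and $U^K$ have data $\psi$ and $\Pi_K\psi$, and put
$Z=U^K-\Pi_KU\in X_n^0$. Then $a_n(Z,Z)=a_n(U-\Pi_KU,Z)$. Since $\Pi_K$ commutes
with $\DD_n$, Lemma \ref{lem-energy} gives
\[
\|\DD_n(U-U^K)\|_{L^2}\le C\|(1-\Pi_K)\DD_nU\|_{L^2}\le C_MK^{-M}.
\]
By \eqref{green} it follows that
$\|\Pi_K\Lambda_n\psi-\Lambda_n^K\Pi_K\psi\|_{L^2}\le C_MK^{1-M}$. On $E_K$ the
$L^\infty$ norm is at most $CK^{d/2}$ times the $L^2$ norm. Finally,
$(1-\Pi_K)\Lambda_n\psi=O(K^{-M})$ because $\Lambda_n\psi$ is uniformly smooth.
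As $M$ is arbitrary, the proof is complete.
\end{proof}

\subsection{A contour formula}
Fix $1\le K\le Q$, and put
\[
\RR_Q=\{\nu\in\RR:h(\nu)\le Q\},\qquad
\rho=\frac{\lambda^2}6,\qquad S=\frac{4\pi Q}\rho,\qquad r_Q=\frac{\rho}{2SQ}.
\]
Given families $p=(p_\xi)$ and $p'=(p'_\xi)$ of vectors in $\C^d$, indexed by
$\Gamma_K$, define an operator on $E_K$ by
\[
(L[p',p]f)_\xi=\sum_{\zeta\in\Gamma_K}p'_\xi\cdot
B_{\xi-\zeta}(p_\zeta\otimes f_\zeta).
\]
If $T_pf=\sum p_\xi\otimes f_\xi\,e^{2\pi i\xi\cdot y}$, then
$\langle L[p',p]f,f\rangle=\langle BT_pf,T_{\overline{p'}}f\rangle$. Suppose
that there are non-zero $q_\xi\in\C^d$ with
\begin{equation}\label{close}
|p_\xi-q_\xi|\le\rho|q_\xi|,\qquad|p'_\xi-\bar q_\xi|\le\rho|q_\xi|
\end{equation}
for every $\xi$. Then
$\re\langle L[p',p]f,f\rangle\ge(\lambda-3\rho/\lambda)\|T_qf\|^2$, and so
\begin{equation}\label{invert}
\|L[p',p]^{-1}\|\le2\lambda^{-1}\max_\xi|q_\xi|^{-2}.
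\end{equation}

For $\tau\in\C$ we let $L(\tau)=L[p',p]$, where
\begin{align*}
p_\xi&=i(2\pi\xi+\tau n),& p'_\xi&=-p_\xi\qquad(\xi\ne0),\\
p_0&=(1+i\tau)n,& p_0'&=(1-i\tau)n .
\end{align*}
This is the symbol of the truncated system, except that the zero mode has been
shifted to remove the degeneracy at $\tau=0$. If $|\tau|\ge S$, then $p/(i\tau)$
and $p'/(-i\tau)$ satisfy \eqref{close} with $q_\xi=n$. Hence
\begin{equation}\label{large}
\|L(\tau)^{-1}\|\le C|\tau|^{-2},\qquad|\tau|\ge S .
\end{equation}
For real $\tau$ we have $p'=\bar p$ and
\[
|p_\xi|^2=\delta_\xi^2+(\tau+2\pi\xi\cdot n)^2,\qquad\text{where }
\delta_0=1,\quad\delta_\xi=2\pi|P_n\xi|\ \ (\xi\ne0).
\]
Let $n\notin\RR_Q$. Then all $\delta_\xi$ are positive, so $L(\tau)$ is
invertible on $\R$. Let $\CC$ be the positively oriented boundary of the half
disc $\{|\tau|<S,\ \operatorname{Im}\tau>0\}$, and set
\[
G_k=\oint_\CC(i\tau)^kL(\tau)^{-1}\,d\tau,\qquad k=0,1 .
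\]

\begin{lem}\label{lem-contour}
For $n\notin\RR_Q$ and $f,\psi\in E_K$,
\begin{gather}
\re\langle G_0f,f\rangle\ge c\sum_\xi\delta_\xi^{-1}|f_\xi|^2
\ge cQ^{-1}\|f\|^2,\label{accretive}\\
\Lambda_n^K\psi=-\Pi_K\,n\cdot
B\big(\nabla\psi+n\otimes(\Pi_0+G_1G_0^{-1})\psi\big).\label{formula}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{large}, $G_0=\int_\R L(\tau)^{-1}d\tau$. For real $\tau$ write
$L(\tau)=W\mathcal BW$, where $W$ multiplies the mode $\xi$ by $|p_\xi|$. Then
$\re\mathcal B\ge\lambda$ and $\|\mathcal B\|\le\lambda^{-1}$, so
$\re\mathcal B^{-1}\ge\lambda^3$. Thus
$\re\langle L(\tau)^{-1}f,f\rangle\ge\lambda^3\sum|p_\xi|^{-2}|f_\xi|^2$.
Integrating in $\tau$ gives \eqref{accretive}.

Now put
\[
Y(t)=\oint_\CC e^{i\tau t}L(\tau)^{-1}G_0^{-1}\psi\,d\tau,\qquad
U(t)=Y(t)+\int_0^t\Pi_0Y(s)\,ds .
\]
By the residue theorem, $Y$ and its derivatives decay exponentially. Moreover
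$Y(0)=\psi$, $Y'(0)=G_1G_0^{-1}\psi$, and $L(-i\partial_t)Y=0$. We have
$\DD_nU=\DD_nY+n\otimes\Pi_0Y$. In terms of $F=\Pi_KB\DD_nU$, the equation for
$Y$ therefore reads
\[
-\DD_n\cdot F+\Pi_0(n\cdot F)=0 .
\]
Taking the mean shows that $\Pi_0(n\cdot F)$ is a constant multiple of $e^t$. It
decays, so it is zero. Hence $\DD_n\cdot F=0$, and $U=U^K$. Integration by parts
gives $\Lambda_n^K\psi=-n\cdot F(0)$, which is \eqref{formula}.
\end{proof}

\subsection{Dependence on the normal}
A family of functions or operators, depending on $Q$, is called \emph{tame} if
it is smooth in the indicated parameters and its derivatives of each order
$k\ge0$ have norm at most $C_kQ^{C_k}$. Sums and products of tame families are
tame. So are their integrals over parameter-independent contours of length
$O(Q)$. The inverse of a tame family is tame as soon as its norm is bounded by
$CQ^C$.

Non-parallel integer vectors satisfy $|\xi\wedge\zeta|\ge1$. Consequently, the
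caps of radius $r_Q<\frac12Q^{-2}$ around the points of $\RR_Q$ are disjoint.
Also, if $\nu\in\RR_Q$ and $\zeta\in\Gamma_Q$ is not parallel to $\nu$, then
\begin{equation}\label{separation}
|P_n\zeta|\ge|P_\nu\zeta|-Qr_Q\ge\frac1{2Q}\qquad
\text{for }\dist(n,\nu)\le r_Q .
\end{equation}

\begin{prop}\label{prop-tame}
Let $1\le K\le Q$. The following hold with constants depending only on $d$, $N$
and $\lambda$.
\begin{itemize}
\item[(a)] $\Lambda^K_n$ is tame in $n$ on the set $\{\dist(n,\RR_Q)>r_Q/4\}$.
\item[(b)] For each $\nu\in\RR_Q$, $\Lambda^K_{n_\nu(r,\eta)}$ is tame in
$(r,\eta)$ on $[0,r_Q]\times\Ss_\nu$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{formula} and the continuity of $\Lambda_n^K$, it suffices to show that
$G_1G_0^{-1}$ is tame. In case (a), every $\delta_\xi$ is at least $cQ^{-2}$. By
\eqref{invert} and \eqref{large}, $L(\tau)^{-1}$ is then tame, uniformly for
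$\tau\in\CC$. So $G_0$ and $G_1$ are tame, and $G_0^{-1}$ is tame by
\eqref{accretive}.

For (b), write $n=n_\nu(r,\eta)=\nu+r\ell$. The vector $\ell=\ell(r,\eta)$ is
smooth up to $r=0$, and
\[
|\ell|\le1,\qquad|P_n\ell|=\frac{\sin r}r\ge\frac12 .
\]
Call $\xi\in\Gamma_K\setminus\{0\}$ \emph{resonant} if it is parallel to $\nu$,
and in that case put $\tau_\xi=-2\pi\xi\cdot\nu$. These numbers are at distance
at least $2\pi$ from each other and from $0$. They satisfy
\begin{equation}\label{small}
r|\tau_\xi|\le2\pi Qr=\tfrac12\rho Sr,\qquad Sr\le\tfrac12\rho .
\end{equation}
Let $J_\xi(z)$ be the operator that multiplies the mode $\xi$ by $z$ and fixes
all other modes.

\smallskip
\emph{Step 1: the symbol near $\tau_\xi$.} Let $\xi$ be resonant, and let
$\tau=\tau_\xi+z$ with $|z|\le\rho$. Then
\[
p_\zeta=i\big(2\pi(\zeta-\xi)+r\tau_\xi\ell+zn\big),\qquad\zeta\neq0 .
\]
So \eqref{close} holds for the modes $\zeta\ne0,\xi$ with
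$q_\zeta=2\pi i(\zeta-\xi)$. It holds for the zero mode with
$q_0=(1+i\tau_\xi)n$. All these vectors have length at least $1$.

If in addition $z\ne0$ and $|z|\ge Sr$, then by \eqref{small} the vectors
$p_\xi/z$ and $p'_\xi/z$ satisfy \eqref{close} with $q_\xi=in$. Therefore
\begin{equation}\label{annulus}
L(\tau_\xi+z)=J_\xi(z)L'J_\xi(z),\qquad\|(L')^{-1}\|\le C,
\qquad Sr\le|z|\le\rho,\ z\neq0 .
\end{equation}

Next put $z=rw$ with $w\in\CC$. Since $p_\xi=ir(\tau_\xi\ell+wn)$, we have
\[
L(\tau_\xi+rw)=J_\xi(r)\,L_\xi(r,\eta,w)\,J_\xi(r).
\]
Here $L_\xi$ is obtained by replacing $p_\xi$ and $p_\xi'$ with
$\pm i(\tau_\xi\ell+wn)$, and it is tame in $(r,\eta)$ up to $r=0$. We claim
that $\|L_\xi^{-1}\|\le C$ on $\CC$. On the arc $|w|=S$ this follows as in
\eqref{annulus}, by factoring out $J_\xi(w)$ on both sides. For real $w$ we use
\eqref{invert} with $q_\xi=i(\tau_\xi\ell+wn)$, whose length is at least
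$|\tau_\xi||P_n\ell|\ge\pi$. Thus $L_\xi^{-1}$ is tame on
$[0,r_Q]\times\Ss_\nu$, uniformly in $w\in\CC$.

\smallskip
\emph{Step 2: splitting the contour.} Let $\CC'$ be obtained from $\CC$ by
replacing each segment $[\tau_\xi-\rho,\tau_\xi+\rho]$, with $\xi$ resonant, by
the upper half circle with the same endpoints. This contour does not depend on
$(r,\eta)$.

On the real part of $\CC'$ we have $|p_\xi|\ge\rho/2$ for resonant modes, by
\eqref{small}. For the other modes $|p_\zeta|\ge1/Q$, by \eqref{separation} and
$|p_0|\ge1$. On the arcs of $\CC'$ we use \eqref{large} and \eqref{annulus}.
Hence $\|L(\tau)^{-1}\|\le CQ^2$ on $\CC'$, and $L(\tau)^{-1}$ is tame there for
$0\le r\le r_Q$.

For $r>0$, \eqref{annulus} shows that there are no poles in the annuli
$Sr\le|\tau-\tau_\xi|\le\rho$. So Cauchy's theorem gives
\begin{align*}
G_k={}&\oint_{\CC'}(i\tau)^kL(\tau)^{-1}d\tau\\
&+\sum_{\xi\text{ resonant}}r\,J_\xi(r)^{-1}
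\Big(\oint_\CC(i\tau_\xi+irw)^kL_\xi^{-1}\,dw\Big)J_\xi(r)^{-1}.
\end{align*}
All the integrals here are tame. Let $J$ be the product of the $J_\xi(r)$ over
all resonant $\xi$. Both $rJ_\xi(r)^{-1}$ and $J_\xi(r)^{-1}J$ are diagonal,
with entries $1$ or $r$. It follows that $G_0J$ and $G_1J$ extend to tame
families on $[0,r_Q]\times\Ss_\nu$.

\smallskip
\emph{Step 3: inverting $G_0J$.} Split $E_K=E'\oplus E''$ into the resonant
modes and the rest ($E'$ may be trivial), and write
\[
G_0J=\begin{pmatrix}\mathsf a&\mathsf b\\ \mathsf c&\mathsf d\end{pmatrix}.
\]
Let $r>0$. For resonant $\xi$ we have $\delta_\xi\le2\pi Qr$. So for $f'\in E'$,
\eqref{accretive} yields
\[
\re\langle\mathsf af',f'\rangle=r\re\langle G_0f',f'\rangle\ge cQ^{-1}\|f'\|^2 .
\]
Put $\mathsf s=\mathsf d-\mathsf c\,\mathsf a^{-1}\mathsf b$. For $f''\in E''$
let $f=J(-\mathsf a^{-1}\mathsf bf'',f'')$. Then $G_0f=(0,\mathsf sf'')$, and
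therefore
\[
\re\langle\mathsf sf'',f''\rangle=\re\langle G_0f,f\rangle
\ge cQ^{-1}\|f''\|^2 .
\]
Both bounds persist at $r=0$ by continuity. Thus $\mathsf a^{-1}$ and
$\mathsf s^{-1}$ are tame, and by block elimination so is $(G_0J)^{-1}$. We
conclude that $G_1G_0^{-1}=(G_1J)(G_0J)^{-1}$ is tame.
\end{proof}

\section{The regularity of $g^*$}\label{sec-reg}

\subsection{Summation over the truncations}

\begin{prop}\label{prop-str}
Let $B$ be admissible and $\psi$ smooth, both with frequencies in $\Gamma$. Then
$(n,y)\mapsto(\Lambda_n\psi)(y)$ has a decomposition with all the properties
stated for \eqref{decomp}. Each constant depends on $B$ and $\psi$ only through
$\lambda$ and bounds on finitely many derivatives.
\end{prop}

\begin{proof}
For $j\ge0$ put $u_j(n,\cdot)=\Lambda_n^{2^j}\Pi_{2^j}\psi$, and let
$f_j=u_j-u_{j-1}$, with $u_{-1}=0$. By Lemma \ref{lem-galerkin} the $f_j$ are
continuous, their sum is $\Lambda_n\psi$, and $\sup|f_j|\le C_M2^{-jM}$ for
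every $M$. With $Q=2^j$ and $\nu\in\RR_Q$, set
\[
f_{j,\nu}(n,y)=\theta\Big(\frac{\dist(n,\nu)}{r_Q}\Big)
\big(f_j(n,y)-f_j(\nu,y)\big),\qquad
f_{j,0}=f_j-\sum_{\nu\in\RR_Q}f_{j,\nu}.
\]
The functions $f_{j,\nu}$ have disjoint supports. On the cap of radius $r_Q/2$
around $\nu$, the function $f_{j,0}$ equals $f_j(\nu,y)$.

We apply Proposition \ref{prop-tame} with $K=Q$ and, if $j\geq1$, with $K=Q/2$.
On $E_Q$, derivatives in $y$ and the passage from $L^2$ to $L^\infty$ cost only
powers of $Q$. Hence $f_{j,0}$ is tame on $\Ss^{d-1}\times\T^d$, and $f_{j,\nu}$
is tame in polar coordinates on $[0,1]\times\Ss_\nu\times\T^d$. Up to isometry,
these are two fixed compact manifolds. On each of them we have the interpolation
inequality
\[
\|f\|_{C^k}\le C_k\|f\|_{C^0}^{1/2}\|f\|_{C^{2k}}^{1/2}.
\]
The first factor decays faster than any power of $Q$, and the second grows at
most like a fixed power. Therefore
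\[
\|f_{j,0}\|_{C^k}+\|f_{j,\nu}\|_{C^k}\le C_{k,M}2^{-jM}
\qquad\text{for all }k,M,
\]
where the second norm is taken in polar coordinates. Since $f_{j,\nu}$ vanishes
at $r=0$, we also have $\|f_{j,\nu}/r\|_{C^k}\le C\|f_{j,\nu}\|_{C^{k+1}}$.

Take $\sum_jf_{j,0}$ as the smooth part, and
$\sum_{j:\,2^j\ge h(\nu)}f_{j,\nu}$ as the part attached to $\nu$. These have
the required bounds and supports. The rearrangement of the series is legitimate,
because $\RR_Q$ has $O(Q^d)$ elements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-str}]
Apply Proposition \ref{prop-str} to the columns of each $\chi^\gamma$. The
remaining factors $n_\gamma$, $j_n$ and $\widehat B_n^{-1}$ in \eqref{omega} are
smooth in $(n,y)$. Hence the function $\omega$ of \eqref{omega} satisfies
\eqref{decomp} and \eqref{decay}, and it does so for every admissible $B$. For
$B=A^*$, formula \eqref{mu-omega} is Lemma \ref{lem-tail}.
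\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
In polar coordinates, a derivative of order $k$ in $n$ is a combination, with
bounded coefficients, of the operators $r^{i-k}\partial_r^i\nabla_\eta^l$ with
$i+l\le k$. So \eqref{decay} gives
\begin{equation}\label{conormal}
|\nabla_n^k\omega_\nu(n,y)|\le C_{k,M}\,h(\nu)^{-M}\dist(n,\nu)^{1-k},
\qquad k\ge0,\ n\ne\nu .
\end{equation}
Note that $\sum_\nu h(\nu)^{-d-1}<\infty$. The case $k=1$ thus shows that
$\omega$ is Lipschitz in $n$, uniformly in $y$. Together with \eqref{gstar} and
\eqref{mu-omega}, this proves (a).

By (A4) the Gauss map is a diffeomorphism. Let $x_\nu$ be the point with normal
$\nu$. Inserting \eqref{decomp} in \eqref{gstar}, we get
$g^*=g_0+\sum_\nu g_\nu$, where $g_0$ is smooth. Each $g_\nu$ is smooth away
from $x_\nu$, has one-sided directional derivatives at $x_\nu$, and satisfies
\[
|\nabla^kg_\nu(x)|\le C_{k,M}\,h(\nu)^{-M}|x-x_\nu|^{1-k},\qquad k\ge0 .
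\]
The Lipschitz constants of the $g_\nu$ are summable, so (b) follows by dominated
convergence. On a compact subset of $\{n(x)\notin\VV\}$ the distances
$|x-x_\nu|$ are bounded below. The series then converges in every $C^k$, which
proves (e).

For (c), use a smooth partition of unity to split $g_\nu$ into pieces
$g_{\nu,i}$, $i\geq0$, supported where $|x-x_\nu|$ is comparable to $2^{-i}$.
Then
\[
\|g_{\nu,i}\|_{W^{s,p}}\le C_{s,M}\,h(\nu)^{-M}2^{i(s-1-(d-1)/p)}
\]
for integers $s\ge0$, and by interpolation for all $s\ge0$. If $s<1+(d-1)/p$,
these bounds are summable in $i$ and $\nu$.

For (d), let $n(x)\in\mathcal A_\kappa$, so that
$d_\nu:=|x-x_\nu|\ge c\kappa h(\nu)^{-3}$. Work in a chart around $x$, and let
$k\geq1$. At a point $x'$, the function $g_\nu$ differs from its Taylor
polynomial of degree $k$ at $x$ by at most
\[
C_{k,M}\,h(\nu)^{-M}d_\nu^{-k}\,|x'-x|^{k+1}.
\]
If $|x'-x|\le cd_\nu$, this is Taylor's theorem. Otherwise it follows by
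estimating $g_\nu(x')-g_\nu(x)$ and each non-constant term of the polynomial
separately. For $M>3k+d$, both these errors and the Taylor coefficients are
summable in $\nu$.
\end{proof}

\subsection{Optimality}\label{sub-opt}

\begin{proof}[Proof of Theorem \ref{thm-opt}]
Formulas \eqref{omega} and \eqref{mu-omega}, with $B=A^*$, define $\mu(n,\phi)$
also for complex $\phi$ and complex admissible $A$. Let $\mu_1(n)$ be its first
component. For each $\nu\in\RR$ fix $\eta\in\Ss_\nu$, and put
\begin{equation}\label{corner}
\mathcal K_\nu(A,\phi)=\lim_{r\to0^+}
\frac{\mu_1(n_\nu(r,\eta))+\mu_1(n_\nu(r,-\eta))-2\mu_1(\nu)}r .
\end{equation}
The limit exists by \eqref{decomp}. It is zero if $\mu_1$ is differentiable at
$\nu$.

\smallskip
\emph{Step 1: analyticity.} Let $(A,\phi)$ depend affinely on $z\in\C$, with $A$
admissible for $z$ in an open set. The correctors and the solutions of Lemma
\ref{lem-energy} are obtained by inverting holomorphic families of isomorphisms.
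So by \eqref{green}, $\mu_1(n)$ is holomorphic in $z$ for each $n$. By
\eqref{conormal}, the quotients in \eqref{corner} are bounded in terms of
$\lambda$ and a fixed $C^k$ norm of $(A,\phi)$. Vitali's theorem shows that
$\mathcal K_\nu$ is holomorphic in $z$, and that $\partial_z$ commutes with the
limit in \eqref{corner}. The same bound and Cauchy's estimate on complex lines
show that $\mathcal K_\nu$ is continuous on $\mathcal P$.

\smallskip
\emph{Step 2: $\mathcal K_\nu$ is not identically zero.} Let
$\xi=h(\nu)\nu\in\Gamma$, and take
\[
A=(1+z\cos2\pi\xi\cdot y)I,\qquad\phi=(\sin2\pi\xi\cdot y,0,\dots,0).
\]
The system decouples, so we may assume $N=1$. Let $\vartheta\in[0,\pi]$ be the
angle between $n$ and $\nu$, and let a dot denote $\partial_z$ at $z=0$. At
$z=0$ we have $\chi_n=0$ and $j_n=1$, and $\Lambda_n$ multiplies the modes
$\pm\xi$ by $2\pi|\xi|\sin\vartheta$. The cell problem gives
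$-\Delta\dot\chi_n=n\cdot\nabla\cos2\pi\xi\cdot y$, that is,
\[
\dot\chi_n=-\frac{\cos\vartheta}{2\pi|\xi|}\sin2\pi\xi\cdot y .
\]
The derivative of $\widehat B_n$ is zero, and hence
\begin{align*}
\dot\omega&=\cos2\pi\xi\cdot y+n\cdot\nabla\dot\chi_n+\Lambda_n\dot\chi_n\\
&=\sin^2\vartheta\,\cos2\pi\xi\cdot y
-\sin\vartheta\cos\vartheta\,\sin2\pi\xi\cdot y .
\end{align*}
Thus $\dot\mu_1(n)=-\frac12\sin\vartheta\cos\vartheta$. Since $\vartheta=r$ at
both points $n_\nu(r,\pm\eta)$, we get $\dot{\mathcal K}_\nu=-1$. So
$\mathcal K_\nu\ne0$ for all small $z\ne0$.

\smallskip
\emph{Step 3: genericity.} The set $\mathcal P$ is an open convex subset of a
Fr\'echet space. Join any of its points by a segment to a pair from Step 2. On
this segment $\mathcal K_\nu$ is real analytic and not identically zero. Hence
the open set $\{\mathcal K_\nu\ne0\}$ is dense. By Baire's theorem, the
intersection of these sets over $\nu\in\RR$ is a dense $G_\delta$. For a pair in
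it, $\mu_1$ is not differentiable at any $\nu\in\RR$.

Fix such a pair, and use normal coordinates $x=r\eta$ at $\nu$. By
\eqref{decomp} and \eqref{conormal},
\[
\mu_1(x)=\mu_1(0)+H(x)+R(x),
\]
where $H$ is Lipschitz and positively homogeneous of degree one, and
$\|\nabla R\|_{L^\infty(|x|<r)}\to0$ as $r\to0$. Since
$H(\eta)+H(-\eta)=\mathcal K_\nu\ne0$, the gradient of $H$ is not constant. The
mean oscillation of $\nabla\mu_1$ on $\{|x|<r\}$ therefore has a positive limit
as $r\to0$. But in dimension $d-1$, functions of class $W^{(d-1)/p,\,p}$ have
vanishing mean oscillation \cite{BN}. So $\mu_1$ is not of class
$W^{1+(d-1)/p,\,p}$ near $\nu$. Finally, $g^*$ is the composition of
$\mu(\cdot,\phi)$ with the Gauss map, which is a diffeomorphism.
\end{proof}

The same proof gives genericity within the symmetric tensors, or within the
isotropic ones $a(y)I$. Both classes are convex and contain the examples of
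Step 2.

\subsection{H\"older continuous coefficients}
In this subsection $A$ is smooth until the last step, but the constants $C$ and
$c$ depend only on $d,N,\lambda,\sigma$ and $\|A\|_{C^{0,\sigma}}$. The
correctors of $A$ and $A^*$ are then bounded by $C$ in $C^{1,\sigma}$. Let
$\widehat A$ be the homogenized tensor, which is bounded and elliptic in terms
of $\lambda$. As before, $\delta_\xi=2\pi|P_n\xi|$ for $\xi\ne0$.

We will bound the derivative of the tail by a bilinear estimate in the spirit of
Dahlberg \cite{Da}. It rests on the following lemma.

\begin{lem}\label{lem-split}
Let $n$ be irrational. Let $U$ be a smooth solution of $\DD_n\cdot A\DD_nU=0$ in
$\T^d\times\R_+$, with $|U|\le1$ and $\|\DD_nU\|_{L^2(t>1)}\le1$. Then for $t>1$
\[
(A-\widehat A)\DD_nU=\DD_n\cdot G,\qquad U=H+R,\qquad
\|G\|_{L^2(t>1)}+\|R\|_{L^2(t>1)}\le C .
\]
The zero mode of $H$ is constant. For $\xi\ne0$ and $t\ge2$,
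\[
|H_\xi(t)|+\delta_\xi^{-1}|(\DD_nH)_\xi(t)|\le b_\xi\,e^{-c\delta_\xi(t-2)},
\qquad\text{where }\sum_{\xi\neq0} b_\xi^2\le C .
\]
In particular, $\|\DD_nH\|_{L^2(t>3)}\le C$.
\end{lem}

\begin{proof}
Let $\chi^\gamma$ be the correctors of $A^*$, and let $\bc\in\R^N$ be a unit
vector. The field $q=A^*(e_\gamma\otimes\bc+\nabla\chi^\gamma\bc)$ is bounded
and divergence free, and its mean is $\widehat A^*(e_\gamma\otimes\bc)$. The
flux corrector
$\Sigma_{\alpha\beta}=\Delta^{-1}(\partial_\alpha q_\beta-\partial_\beta q_\alpha)$
is bounded and antisymmetric, and
$\partial_\alpha\Sigma_{\alpha\beta}=q_\beta-\int q_\beta$. Denote the
components of $\DD_n$ by $\DD^\alpha$. Using the antisymmetry and the equation
for $U$, we find
\[
(e_\gamma\otimes\bc)\cdot(A-\widehat A)\DD_nU
=\DD^\alpha\big(\Sigma_{\alpha\beta}\cdot\DD^\beta U
-\chi^\gamma\bc\cdot(A\DD_nU)_\alpha\big).
\]
This defines $G$, and $|G|\le C|\DD_nU|$.

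Extend $G$ by zero to $t<1$, and solve
$\DD_n\cdot\widehat A\DD_nR=-\DD_n\cdot\DD_n\cdot G$ on $\T^d\times\R$ by the
Fourier transform. The multiplier is a bounded function of $2\pi\xi+\tau n$, so
$\|R\|_{L^2}\le C$. The function $H=U-R$ solves $\DD_n\cdot\widehat A\DD_nH=0$
for $t>1$. Each of its modes is the sum of a bounded function and a square
integrable one. The zero mode is affine in $t$, and hence constant.

For $\xi\ne0$ write $H_\xi(t)=e^{-2\pi i(\xi\cdot n)t}Y(\delta_\xi t)$. Then
\[
(i\eta+n\partial_s)\cdot\widehat A(i\eta+n\partial_s)Y=0,\qquad
\eta=P_n\xi/|P_n\xi| .
\]
By ellipticity this system has no purely imaginary exponents, so $Y$ decays. The
energy estimate gives $\|Y\|^2_{H^1(s,\infty)}\le C|Y(s)|^2$, which is a
differential inequality for the left side. With the equation, it yields
\[
|Y(s)|+|Y'(s)|\le Ce^{-c(s-s_0)}|Y(s_0)|,\qquad s\ge s_0 .
\]
Take $s_0=\delta_\xi t_0$ and average over $t_0\in(1,2)$. This gives the stated
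bound with $b_\xi=C\|H_\xi\|_{L^2(1,2)}$, and
$\sum b_\xi^2\le C\|H\|^2_{L^2(1<t<2)}\le C$. The last assertion follows because
$\delta e^{-2c\delta}$ is bounded for $\delta>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-holder}]
First let $A$, $\phi$ and $\psi$ be smooth and real, with the $C^{1,\sigma}$
norms of $\phi$ and $\psi$ at most $1$. Put
\[
\mathcal E(n)=\int_{\T^d}\psi\cdot\Lambda^A_n\phi
=\int_{\T^d}\phi\cdot\Lambda_n^{A^*}\psi .
\]
The energy estimate gives $|\mathcal E|\le C$. By \eqref{mu-omega} and
\eqref{omega}, it suffices to show that $\mathcal E$ has Lipschitz constant at
most $C$. We know from Proposition \ref{prop-str}, with $\Gamma=\Z^d$, that
$\mathcal E$ is Lipschitz. So we need only bound its gradient at almost every
$n$. We may assume that $\mathcal E$ is differentiable at $n$, and that $n$
belongs to some $\mathcal A_\kappa$ and is a density point of it.

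\smallskip
\emph{Step 1: the derivative.} Let $U_m$ and $U_m^*$ be the solutions in
direction $m$ for $(A,\phi)$ and $(A^*,\psi)$. For $m\in\mathcal A_\kappa$ we
have $|\xi|\le\kappa^{-1}|\xi|^3|P_m\xi|$. By Lemma \ref{lem-energy}, the full
gradients $\nabla_{y,t}U_m$ and $\nabla_{y,t}U^*_m$ are therefore bounded in
$L^2$, uniformly in $m\in\mathcal A_\kappa$. This bound depends on $\kappa$, but
we use it only qualitatively. As $m\to n$ in $\mathcal A_\kappa$, uniqueness
shows that $\nabla_{y,t}U_m\to\nabla_{y,t}U_n$ weakly.

Let $a_m$ be the form of $A$. Since $U_n^*\in X_m$ and $U_m\in X_n$,
\eqref{green} gives $\mathcal E(m)=a_m(U_m,U_n^*)$ and
$\mathcal E(n)=a_n(U_m,U_n^*)$. As $\DD_m-\DD_n=(m-n)\partial_t$, we obtain
\begin{align*}
\mathcal E(m)-\mathcal E(n)={}&\iint A\big((m-n)\otimes\partial_tU_m\big)
\cdot\DD_mU_n^*\\
&+\iint A\DD_nU_m\cdot\big((m-n)\otimes\partial_tU_n^*\big).
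\end{align*}
Because $n$ is a density point, every unit vector $\eta\perp n$ is a limit of
$(m-n)/|m-n|$ with $m\to n$ in $\mathcal A_\kappa$. Hence
\[
\partial_\eta\mathcal E(n)=\iint\partial_tU_n\cdot(\eta\cdot A^*\DD_nU_n^*)
+\iint\partial_tU_n^*\cdot(\eta\cdot A\DD_nU_n).
\]
The two terms have the same form. We estimate the second, and call it $I$.

\smallskip
\emph{Step 2: the bilinear estimate.} Write $U=U_n$ and $W=\partial_tU_n^*$. The
function $W$ lies in $L^2$. It solves the system for $A^*$, because the
coefficients do not depend on $t$. By \eqref{pointwise}, $|W|\le C$. By Lemma
\ref{lem-energy}, $\DD_nW\in L^2$, so we may test the equation with
$(1-\theta(t))^2W$. This gives
\[
\|\DD_nW\|_{L^2(t>1)}\le C\|W\|_{L^2(t<1)}\le C .
\]
Thus Lemma \ref{lem-split} applies, up to a factor $C$, to $U$ with the tensor
$A$ and to $W$ with the tensor $A^*$. Write $U=H+R$ and $W=H'+R'$. Here
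$H'\in L^2(t>1)$, so its zero mode vanishes.

Let $\varphi(t)=1-\theta(t-3)$. By \eqref{pointwise}, inserting $\varphi$ in $I$
changes it by at most $C$. Next we replace $A$ by $\widehat A$. After an
integration by parts, the error is at most
$C\|\DD_n(\varphi W)\|_{L^2}\|G\|_{L^2(t>1)}\le C$. Therefore
\begin{align*}
|I|\le C&+\Big|\iint\varphi R'\cdot(\eta\cdot\widehat A\DD_nU)\Big|
+\Big|\iint\varphi H'\cdot(\eta\cdot\widehat A\DD_nR)\Big|\\
&+\Big|\iint\varphi H'\cdot(\eta\cdot\widehat A\DD_nH)\Big| .
\end{align*}
The first integral is at most $C\|R'\|_{L^2(t>1)}\|\DD_nU\|_{L^2}\le C$. After
an integration by parts, the second is at most
$C\|\DD_n(\varphi H')\|_{L^2}\|R\|_{L^2(t>1)}\le C$. By Parseval's identity, the
third is at most
\[
C\sum_{\xi\ne0}b_\xi b'_\xi\int_2^\infty\delta_\xi\,e^{-2c\delta_\xi(t-2)}\,dt
\le C\sum_{\xi\neq0}b_\xi b'_\xi\le C ,
\]
where the $b'_\xi$ are the constants of Lemma \ref{lem-split} for $W$. The small
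divisors $\delta_\xi$ have cancelled. This proves the theorem for smooth $A$ and
$\phi$.

\smallskip
\emph{Step 3: approximation.} In general, mollify $A$ and $\phi$. This preserves
(A2) and does not increase the H\"older norms. The resulting tails are uniformly
bounded and uniformly Lipschitz in $n$. A subsequence of them converges
uniformly to a function $\mu$ with the same bounds.

Fix an irrational $n$ and $a\in\R$. By \eqref{pointwise}, a further subsequence
of the solutions of \eqref{layer} converges, locally uniformly and weakly in
$H^1_{\rm loc}$, to a bounded solution $v$ for $(A,\phi)$. This is the only
bounded solution. Indeed, by the boundary Lipschitz estimate of \cite{AL}, a
bounded solution with zero data has gradient $O(1/T)$ in the half ball of radius
$T$, for every $T$. The estimate \eqref{rate} passes to the limit. It shows that
$v(y)\to\mu(n)$ uniformly as $y\cdot n\to\infty$.
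\end{proof}

\subsection{Concluding remarks}
Convexity was used only through Theorem \ref{thm-GM} and the invertibility of
the Gauss map. The right side of \eqref{gstar} is Lipschitz on any smooth
boundary. So Theorem \ref{thm-main}(a) holds whenever the homogenized data is
given by \eqref{gstar}, for instance on the domains of finite type studied in
\cite{Zh}.

The picture obtained here lies between the smooth data of the constant
coefficient case and the generic discontinuity found by Feldman and Kim
\cite{FK} for fully nonlinear equations. It resembles the behaviour of effective
surface tensions in periodic media, which can have corners at a dense set of
directions; see \cite{FM}.

We have not treated the Neumann problem of \cite{SZ1,SZ2}. Nor do we know
whether Theorem \ref{thm-holder} holds for bounded measurable coefficients. The
bound on $\partial_tU$ in \eqref{pointwise} is the main step for which we have
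no substitute in that case.

\end{document}
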